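\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\jx}{\langle\xi\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Instability and Symmetry Breaking of Boundary Layers\\
of the Boltzmann Equation in a Three-dimensional Half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the hard sphere Boltzmann equation in a three-dimensional half-space with the complete condensation boundary condition. Small boundary layers are known to be stable when the far-field Mach number satisfies $\mathcal M_\infty<-1$. We show that stability fails for slow condensation. For any far-field temperature and any nonzero tangential velocity, large or small, the slab-symmetric layer is linearly and nonlinearly unstable once $\mathcal M_\infty<0$ is close enough to zero. Moreover, the same constant boundary data support travelling waves that are not slab-symmetric. The instability is caused by the acoustic impedance of the Knudsen layer.
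\end{abstract}

\noindent{\it Keywords:} Boltzmann equation, boundary layers, condensation, instability, travelling waves

\noindent{\it 2020 Mathematics Subject Classification:} 35B32; 35B35; 35Q20; 76P05.

\section{Introduction}

The flow of a vapor onto its condensed phase is described by the half-space problem of the Boltzmann equation. It is customary to look for stationary solutions that depend only on the distance from the interface. This leaves two questions: whether such layers are stable in three dimensions, and whether uniform boundary data really force slab-symmetry. Our aim is to show that both answers are negative for slow condensation at oblique incidence.

Let $x=(x_1,x')\in\R^3_+=\{x_1>0\}$ and $\xi\in\R^3$. The density $F(t,x,\xi)$ solves
\begin{subequations}\label{B}
\begin{gather}
\partial_tF+\xi\cdot\nabla_xF=Q(F,F),\label{B1}\\
F|_{x_1=0}=\rho_wM_w\quad(\xi_1>0),\qquad F\to M_\infty\quad(x_1\to\infty).\label{B2}
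\end{gather}
\end{subequations}
Here $Q$ is the symmetric bilinear operator determined by
\[
Q(F,F)=\int_{\R^3\times S^2}\{F(\xi')F(\xi_*')-F(\xi)F(\xi_*)\}\,|(\xi-\xi_*)\cdot\omega|\,d\xi_*d\omega,
\]
where $\xi-\xi'=\xi_*'-\xi_*=[(\xi-\xi_*)\cdot\omega]\omega$. With $M[\rho,u,T]=\rho(2\pi T)^{-3/2}e^{-|\xi-u|^2/2T}$, we take
\[
M_w=M[1,0,1],\qquad M_\infty=M[1/T_\infty,(-\e T_\infty,U_\infty),T_\infty].
\]
Thus the wall temperature and the far-field pressure are normalized to one. The constant $\rho_w$ is the saturation density, $U_\infty\in\R^2$ is the tangential velocity, and $\e>0$ is the mass flux into the wall. The sound speed and the Mach number are
\[
c_\infty=\sqrt{5T_\infty/3},\qquad \mathcal M_\infty=-\e T_\infty/c_\infty .
\]

Let us recall what is known, beginning with stationary slab-symmetric solutions. The linear problem was solved by Bardos, Caflisch, and Nicolaenko \cite{BCN} and by Coron, Golse, and Sulem \cite{CGS}. Ukai, Yang, and Yu \cite{UYY03} constructed small nonlinear layers for $\mathcal M_\infty\ne0,\pm1$; see \cite{Go,JLWY} for the degenerate values and for other kernels. Problem \eqref{B} itself has been studied asymptotically and numerically by Sone, Aoki, and their collaborators \cite{Sone}, with a tangential velocity in \cite{ANSS}. They found that for $-1<\mathcal M_\infty<0$ one may prescribe the far-field velocity and temperature, and that these determine the pressure ratio. Rigorous results near equilibrium are due to Liu and Yu \cite{LY} and to Bernhoff and Golse \cite{BG}.

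Much less is known about stability. Ukai, Yang, and Yu \cite{UYY04} proved it for small layers with $\mathcal M_\infty<-1$ under slab-symmetric perturbations; see also \cite{DWY}. Sakamoto, Suzuki, and Zhang \cite{SSZ} removed the symmetry. They proved existence, uniqueness, and stability of small stationary and time-periodic layers in $\R^3_+$, again for $\mathcal M_\infty<-1$. Chen, Chen, and Duan \cite{CCD} recently treated the equilibrium at rest with diffuse reflection, and describe the stability of nontrivial layers for general $\mathcal M_\infty$ as largely open. To our knowledge, no boundary layer of the Boltzmann equation has been proved to be unstable. Symmetry breaking is known in other geometries, for instance for convection under gravity \cite{AEMN}.

The mechanism that we use has a counterpart in duct acoustics. There it is known that an inviscid shear flow along an absorbing wall can be unstable \cite{Br,RD}. Wall permeability is also known, from computations, to destabilize suction layers \cite{TC}. We show that the condensing interface acts on the gas as such a wall.

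\subsection{Notation}

We identify $\R^2$ with $\{0\}\times\R^2$, and set $\jx=1+|\xi|$ and $\psi=(1,\xi_1,\xi_2,\xi_3,|\xi|^2)$. Integrals without a measure are taken over $\xi\in\R^3$. For $V=(U,T)\in\R^2\times(0,\infty)$ let
\[
M_V^\e=M[1/T,(-\e T,U),T],\qquad M_V=M^0_V .
\]
Then $M_\infty=M^\e_{V_\infty}$ with $V_\infty=(U_\infty,T_\infty)$. The \emph{suction profile} $V_0(y)=(U_0,T_0)(y)$ is the solution of
\begin{equation}\label{prof}
\sqrt T\,\dot U=a_1(U_\infty-U),\quad
\sqrt T\,\dot T=a_2\{5(T_\infty-T)+|U_\infty-U|^2\},\quad (U,T)(0)=(0,1),
\end{equation}
where the dot is $d/dy$ and the transport constants $a_1,a_2>0$ are defined in \eqref{Lam}. Using the variable $\int_0^y T^{-1/2}dy$, one sees that $V_0$ exists for all $y\ge0$, that $T_0\ge\min\{1,T_\infty\}$, and that $V_0\to V_\infty$ exponentially. We always put $y=\e x_1$ and $M_0=M_{V_0(y)}$.

Fix a compact neighborhood $\mathcal K\subset\R^2\times(0,\infty)$ of the closure of the orbit of $V_0$. Fix also $\beta>7/2$ and a Maxwellian $\mu=M[1,0,T_*]$ with $T_*>2\max_{\mathcal K}T$. Let $H=L^2(\mu^{-1}d\xi)$ and $H^*=L^2(\mu\,d\xi)$, and let $B_b$ be the space with norm $\|\jx^b\mu^{-1/2}G\|_{L^\infty_\xi}$. For functions of space and velocity we write
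\[
\|G\|=\|G\|_{L^2(H)},\qquad \|G\|_b=\|G\|_{L^\infty(B_b)},\qquad [[G]]_b=\|G\|+\|G\|_b,
\]
the space domain being $\R_+$ or $\R^3_+$. Finally,
\[
\cL_FG:=2Q(F,G)=-\nu_FG+K_FG,\qquad \cL_V:=\cL_{M_V},
\]
where $\nu_F$ is the collision frequency. The constants in $\lesssim$ and $O(\cdot)$ are independent of $\e$, except in Subsection \ref{ssF} and Sections \ref{sN} and \ref{sW}, where $\e$ is fixed.

\subsection{Main results}

The layers that we study are the following. They are the ones predicted by the asymptotic theory \cite{Sone}. We include a construction because we need bounds uniform in $\e$ without any smallness of $|U_\infty|+|T_\infty-1|$.

\begin{proposition}\label{P1}
Let $U_\infty\in\R^2$ and $T_\infty>0$. There is $\gamma_0>0$ such that, for every small $\e>0$, problem \eqref{B} with some $\rho_w=\rho_w^\e=1+O(\e)$ has a stationary solution $F^\e(x_1,\xi)\ge0$ satisfying
\begin{equation}\label{Fe}
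|F^\e-M_0|\lesssim\e\mu,\qquad |F^\e-M_\infty|\lesssim e^{-\gamma_0\e x_1}\mu .
\end{equation}
\end{proposition}

In the three theorems below we assume only that
\begin{equation}\label{hyp}
T_\infty>0,\qquad U_\infty\neq0 .
\end{equation}
We fix any unit vector $\mathbf e\in\R^2$ such that $u_\infty:=\mathbf e\cdot U_\infty$ satisfies $0<|u_\infty|\le c_\infty$. Such vectors always exist. Let $Z>0$ be the absolute constant defined by the Milne problem in Lemma \ref{Milne}. For $\im c>0$ set
\begin{equation}\label{disp}
D(c)=T_\infty^{-1}(u_\infty-c)^2+iZc\,m(c),\qquad m(c)=\sqrt{1-(u_\infty-c)^2/c_\infty^2},\quad\re m>0 .
\end{equation}

\begin{theorem}[Linear instability]\label{T1}
Assume \eqref{hyp}. The function $D$ has exactly one zero $c_0$ in $\{\im c>0\}$. For small $\alpha>0$ there are numbers $c_\alpha$, with $\im c_\alpha>0$ and $c_\alpha\to c_0$ as $\alpha\to0$, that have the following property. If $\alpha$ is fixed and $\e$ is small enough, the linearization of \eqref{B} at $F^\e$ has a solution
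\[
e^{i\e\alpha(\mathbf e\cdot x'-c^\e t)}\,G(x_1,\xi),\qquad 0<[[G]]_\beta<\infty,
\]
where $c^\e\to c_\alpha$ as $\e\to0$. In particular, this solution grows exponentially in time.
\end{theorem}

Let $\cX$ be the space of functions on $\R^3_+\times\R^3$ that have finite norm and satisfy $\|1_{\{x_1>n\}}G\|_\beta\to0$ as $n\to\infty$. The norm may be either $\|\cdot\|_\beta$ or $[[\cdot]]_\beta$.

\begin{theorem}[Nonlinear instability]\label{T2}
Assume \eqref{hyp} and let $\e$ be small. There are $\theta>0$, a function $0\le g\in\cX$ with bounded support in $\xi$, numbers $\delta_j\downarrow0$, and times $t_j=O(|\log\delta_j|)$ such that the solution $F_j$ of \eqref{B} with $\rho_w=\rho^\e_w$ and initial data $F^\e+\delta_jg$ exists on $[0,t_j]$, is nonnegative, and satisfies
\[
\|F_j(t_j)-F^\e\|_{\cX}\ge\theta .
\]
\end{theorem}

\begin{theorem}[Loss of slab-symmetry]\label{T3}
Assume \eqref{hyp} and let $\e$ be small. There are $(\omega_j,\kappa_j,\rho_j)\to(\omega_*,\kappa_*,\rho_w^\e)$, with $\kappa_*>0$, and nonnegative solutions
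\[
F_j=F_j(\omega_jt+\kappa_j\mathbf e\cdot x',\,x_1,\,\xi)
\]
of \eqref{B} with $\rho_w=\rho_j$, which are $2\pi$-periodic and not constant in the first argument. For some $\sigma>0$ they satisfy $\|e^{\sigma x_1}(F_j-F^\e)\|_\beta\to0$.
\end{theorem}

Equation \eqref{B1} is invariant under $F\mapsto aF(at,ax,\xi)$. Taking $a=\rho_w^\e/\rho_j$, we obtain infinitely many time-periodic or stationary layers without slab-symmetry. They have exactly the boundary data, far-field velocity, and far-field temperature of $F^\e$.

If $T_\infty=1$ and $|U_\infty|$ is small, the boundary data are $O(|U_\infty|+\e)$ in the norm of \cite{UYY03}. Hence the stability theorem of \cite{SSZ} has no extension to subsonic condensation with a smallness threshold that is uniform as $\mathcal M_\infty\uparrow0$. Our results do not exclude stability at a fixed Mach number for data that are small depending on it, and they say nothing about $U_\infty=0$. The constant $\theta$ may depend on $\e$.

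Note that $F^\e$ has two scales: a shear layer of width $1/\e$ and a Knudsen layer of width one. Perturbations of wave length $1/\e$ obey the linearized Euler equations in the shear layer. The Knudsen layer imposes on them the condition $q=-Zw$ between pressure and normal velocity. We show that this inviscid problem has an unstable eigenvalue, and transfer it to the Boltzmann equation by a resolvent estimate uniform in $\e$. Two observations make the estimate short. First, the energy weight $1/(M_0+\e\mu)$ handles large variations of $M_0$ without the decomposition of Caflisch \cite{Ca}. Second, the only term of indefinite sign that survives in the limit contains the normal velocity, which is compact by conservation of mass.

The paper is organized as follows. Section \ref{sR} sets up the eigenvalue problem, and Section \ref{sP} collects estimates on the collision and transport operators. Proposition \ref{P1} is proved in Section \ref{sS}. Theorems \ref{T1}, \ref{T2}, and \ref{T3} are proved in Sections \ref{sL}, \ref{sN}, and \ref{sW}, respectively.

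\section{Reformulation}\label{sR}

Write $\cL^\e=\cL_{F^\e}=-\nu^\e+K^\e$. The perturbation $G=F-F^\e$ solves
\begin{equation}\label{pert}
\partial_tG+\xi\cdot\nabla_xG-\cL^\e G=Q(G,G),\qquad G|_{x_1=0}=0\quad(\xi_1>0).
\end{equation}
From now on, in problems on the half-line, we write $x$ for $x_1$. Modes proportional to $e^{\lambda t+ik\cdot x'}$ lead to
\begin{equation}\label{res}
(\lambda+ik\cdot\xi+\xi_1\partial_x-\cL^\e)G=S,\qquad G|_{x=0}=0\quad(\xi_1>0).
\end{equation}
For $\re\lambda\ge0$ and $k\in\R^2$, let $\cR(\lambda,k)$ be the inverse of $\lambda+ik\cdot\xi+\xi_1\partial_x+\nu^\e$ with zero incoming data, and put $A(\lambda,k)=K^\e\cR(\lambda,k)$. Then \eqref{res} is equivalent to
\[
G=\cR g,\qquad (I-A)g=S .
\]
We call $\lambda$ an \emph{eigenvalue} for $k$ if $I-A(\lambda,k)$ has a nontrivial kernel in $L^2(H)$.

For Theorem \ref{T1} we take $k=\e\alpha\mathbf e$ and $\lambda=-i\e\alpha c$. After replacing $S$ by $\e S$, problem \eqref{res} becomes
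\begin{equation}\label{sc}
i\alpha(\mathbf e\cdot\xi-c)G+\xi_1\partial_yG-\e^{-1}\cL^\e G=S,\qquad G|_{y=0}=0\quad(\xi_1>0).
\end{equation}

\section{Preliminaries}\label{sP}

In this section and the next, the estimates use only $T_*>\max_{\mathcal K}T$. We say that a kernel $\mathsf k$ is of \emph{Grad type} if
\[
|\mathsf k(\xi,\xi_*)|\le \frac{Ce^{-|\xi-\xi_*|^2/C}}{|\xi-\xi_*|},\qquad
\int\big(|\mathsf k(\xi,\xi_*)|+|\mathsf k(\xi_*,\xi)|\big)d\xi_*\le \frac C{\jx}.
\]
By the Schur test, the part of $\mathsf k$ outside $\{|\xi|,|\xi_*|\le\ell\}$ has norm $O(\ell^{-1/2})$ on $L^2_\xi$. The remaining part is Hilbert--Schmidt. Hence such operators are compact, and almost everywhere convergence of kernels with a common constant $C$ implies convergence in operator norm.

The following facts are classical; see \cite[Chapter 3]{Gl} and \cite[Proposition 3.1]{SSZ}.

\begin{proposition}\label{Grad}
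Let $M$ be a Maxwellian whose parameters lie in a compact set.
\begin{enumerate}
\item[(i)] We have $\nu_M\simeq\jx$, and $K_F$ has the kernel
\[
\frac4{|\xi-\xi_*|}\int_{\xi+(\xi-\xi_*)^\perp}F\,dS-2\pi|\xi-\xi_*|F(\xi).
\]
If $\overline K_F$ denotes the same operator with a plus sign, then $M^{-1/2}\overline K_MM^{1/2}$ is of Grad type.
\item[(ii)] $\cL_M$ is self-adjoint and nonpositive on $L^2(M^{-1}d\xi)$, with kernel spanned by $\psi M$. If $\int\psi G=0$, then $-\int\overline G\cL_MG/M\gtrsim\int\jx|G|^2/M$.
\item[(iii)] The operator $Q$ satisfies
\[
\|Q(G_1,G_2)\|_{\beta-1}\lesssim\|G_1\|_\beta\|G_2\|_\beta,\qquad
\|Q(G_1,G_2)\|\lesssim[[G_1]]_\beta[[G_2]]_\beta .
\]
The first bound also holds for the gain part $Q^+$.
\end{enumerate}
\end{proposition}

In particular, if $|F|\le a\mu$, then $|\nu_F|\lesssim a\jx$. Moreover $K_F$ is compact on $H$, and it maps $H\to H\cap B_0$ and $B_b\to B_{b+1}$ with norms $O(a)$.

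The next lemma allows us to use a local Maxwellian weight with a fixed tail. We write $(G_1,G_2)_W=\int G_1\overline{G_2}/W$, and $|\cdot|_W$ for the corresponding norm.

\begin{lemma}\label{wt}
Let $W=M_V+\delta\mu$ with $V\in\mathcal K$. As $\delta\to0$, the difference
\[
W^{-1/2}\cL_VW^{1/2}-M_V^{-1/2}\cL_VM_V^{1/2}
\]
tends to zero in the operator norm of $L^2_\xi$, uniformly in $V$. For small $\delta$, with constants independent of $\delta$,
\begin{equation}\label{coer}
|\jx^{-1/2}\cL_VG|_W\lesssim|\jx^{1/2}G|_W,\qquad
-\re(\cL_VG,G)_W\gtrsim|\jx^{1/2}G|_W^2\quad\text{if }\textstyle\int\psi G=0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $M_V\lesssim\mu$ and
\begin{equation}\label{ratio}
\frac{W(\xi_*)}{W(\xi)}\le\max\Big\{\frac{M_V(\xi_*)}{M_V(\xi)},\frac{\mu(\xi_*)}{\mu(\xi)}\Big\}.
\end{equation}
So the kernel of $W^{-1/2}K_{M_V}W^{1/2}$ is dominated by that of $M_V^{-1/2}\overline K_{M_V}M_V^{1/2}+C\mu^{-1/2}\overline K_\mu\mu^{1/2}$. It is therefore of Grad type uniformly in $\delta$ and $V$. It converges pointwise along any sequence $(\delta_j,V_j)\to(0,V)$, which gives the first claim. Now \eqref{coer} follows from Proposition \ref{Grad}(ii), because $f=G/\sqrt W$ satisfies
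\[
\textstyle\int\psi\sqrt{M_V}f=\int\psi(\sqrt{M_V}-\sqrt W)f=O(\sqrt\delta)\|f\|_{L^2_\xi}.\qedhere
\]
\end{proof}

In the next lemma $\cR$ may be formed with any frequency $\nu(x,\xi)\simeq\jx$, say $\nu\ge\nu_0\jx$.

\begin{lemma}\label{boot}
Let $K(x)$ be the sum of $K_{F(x)}$, where $|F|\lesssim\mu$, and of finitely many operators $g\mapsto a\int\xi_1\chi g$, where $a\in L^\infty(B_\beta)$ and $\jx\chi\in L^\infty(H^*)$. Let $\varpi(x)>0$ satisfy $|\varpi'|\le\nu_0\varpi/4$. Then, uniformly in $\re\lambda\ge0$ and $k$,
\begin{equation}\label{Rb}
\|\varpi\jx\cR g\|\lesssim\|\varpi g\|,\qquad\|\varpi\cR g\|_\beta\lesssim\|\varpi g\|_{\beta-1}.
\end{equation}
Moreover, $g-K\cR g=S$ implies
\begin{equation}\label{L2Li}
[[\varpi g]]_{\beta-1}\lesssim\|\varpi g\|+[[\varpi S]]_{\beta-1}.
\end{equation}
\end{lemma}

\begin{proof}
The kernel of $\varpi\cR\varpi^{-1}$ in the space variable is bounded by
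\[
|\xi_1|^{-1}e^{-\frac34\nu_0\jx|x-s|/|\xi_1|}\lesssim|\xi_1|^{-1/3}|x-s|^{-2/3}e^{-\nu_0|x-s|/2}.
\]
The left-hand side has integral $O(\jx^{-1})$, which gives \eqref{Rb}. A kernel of Grad type satisfies $\int(|\mathsf k|+|\mathsf k|^2)|\xi_{*1}|^{-2/3}d\xi_*\lesssim1$. Hence $|K|\,|\xi_1|^{-1/3}$ maps $H$ into $H\cap B_0$; for the finite rank part this is immediate. By Young's inequality, $\varpi K\cR\varpi^{-1}$ maps $L^2(H)\to L^4(H)$ and $L^4(H)\to L^\infty(H\cap B_0)$. Each further application gains one power of $\jx$, up to $\beta$. So for some $n$ the operator $\varpi(K\cR)^n\varpi^{-1}$ maps $L^2(H)$ into $L^\infty(B_\beta)$. Now use $g=(K\cR)^ng+\sum_{j<n}(K\cR)^jS$.
\end{proof}

Since our solutions are unstable, their positivity cannot be deduced from stability. We argue directly, in the manner of Arkeryd and Nouri \cite{AN}.

\begin{lemma}\label{pos}
There is $\delta_0>0$ with the following property. Let $F$ be a real mild solution of \eqref{B1}, for $t\in\R$ or for $t\in[0,t_1]$. Suppose that its incoming data, and its initial data if any, are nonnegative. If $\sup_t\|F-M_0\|_\beta\le\delta_0$, then $F\ge0$.
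\end{lemma}

\begin{proof}
We have $\nu_F\gtrsim\jx$. The negative part $F_-$ vanishes for $|\xi|\le\ell$, where $\ell\to\infty$ as $\delta_0\to0$. Also $Q^+(F,F)\ge-2Q^+(M_0+|F-M_0|,F_-)$. Integration along characteristics and Proposition \ref{Grad} give
\[
\sup_t\|F_-\|_\beta\lesssim(\ell^{-2}+\delta_0)\sup_t\|F_-\|_\beta .\qedhere
\]
\end{proof}

\section{Slab-symmetric stationary solutions}\label{sS}

We add to the equation a damping term that turns out to vanish on the solution. This idea goes back to \cite{CGS,UYY03}; our choice of damping follows \cite{LLS}.

\subsection{The damped problem}

Let
\[
X=\partial_V\log M_V=\Big(\frac{(\xi_2,\xi_3)-U}{T},\ \frac{|\xi-U|^2-5T}{2T^2}\Big)=:N(V)\psi .
\]
The flux $\int\xi_1\psi M_V=(0,1,0,0,0)$ does not depend on $V$. Hence $\int\xi_1X\otimes\psi M_V=0$.

The transpose $\cL_V^*\phi=M_V^{-1}\cL_V(M_V\phi)$ is a compact perturbation of $-\nu_{M_V}$, so it is Fredholm of index zero from $\jx^{-1}H^*$ to $H^*$. Since $H^*\subset L^2(M_Vd\xi)$, its kernel is spanned by $\psi$. Its range is then the annihilator of $\psi M_V$. Thus there is a unique triple $\phi=\phi(V)$ in $\jx^{-1}H^*$ with
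\[
\textstyle\cL_V^*\phi=\xi_1X,\qquad\int\phi\otimes\psi M_V=0 .
\]
It is odd in $\xi_1$ and smooth in $V$. Iterating $\nu_{M_V}M_V\phi=K_{M_V}(M_V\phi)-\xi_1XM_V$ shows that $M_V\phi$ is also smooth in $V$ with values in $B_{\beta+1}$. By symmetry, scaling, and Proposition \ref{Grad}(ii), there are constants $a_1,a_2>0$ such that
\begin{equation}\label{Lam}
\Lambda:=\int\xi_1\phi\otimes XM_V=-\operatorname{diag}\Big(\frac1{a_1T^{1/2}},\frac1{a_1T^{1/2}},\frac1{2a_2T^{3/2}}\Big).
\end{equation}

Put $\chi=(\psi,\phi)$ and $\cG=\int\xi_1\chi\otimes\chi M_V$. This symmetric $8\times8$ matrix couples only components of opposite parity in $\xi_1$. In the bases $(1,X)$ and $(\xi_1,\phi)$, its off-diagonal block is triangular with diagonal blocks $1$ and $\Lambda$. So $\cG$ is invertible. Define
\[
\textstyle\cP_VG=-\cL_VG+\xi_1M_V\,\chi\cdot\int\xi_1\chi G .
\]
By Proposition \ref{Grad}(ii) and the invertibility of $\cG$, the inequality
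\begin{equation}\label{Pc}
(\cP_VG,G)_W\gtrsim|\jx^{1/2}G|^2_W\qquad\text{for all real }G
\end{equation}
holds for $W=M_V$. It persists for $W=M_V+\delta\mu$, uniformly for small $\delta$. This follows from Lemma \ref{wt}, since $\sqrt W$ and $M_V/\sqrt W$ differ from $\sqrt{M_V}$ by at most $\sqrt{\delta\mu}$.

Let $\psi_e=(1,X|_{V=(0,1)})=:N_e\psi$. Its components span the collision invariants that are even in $\xi_1$.

\begin{lemma}\label{lin}
There is $\sigma_0>0$ such that, for $0<\sigma\le\sigma_0$ and small $\e$, the problem
\[
\xi_1\partial_xz+\cP_{V_0(\e x)}z=s,\qquad z(0)=\pi\cdot\psi_eM_w+r\quad(\xi_1>0),\qquad\textstyle\int\xi_1\psi_ez(0)=d
\]
has a unique solution $(z,\pi)$, with $\pi\in\R^4$. Uniformly in $\sigma$ and $\e$,
\[
\|e^{\sigma x}z\|_\beta+|\pi|\lesssim\|e^{\sigma x}s\|_{\beta-1}+\|r\|_{B_\beta}+|d| .
\]
\end{lemma}

\begin{proof}
Let $W=M_0+\delta\mu$, and let $\varpi$ be bounded with $|\varpi'|\le3\sigma_0\varpi$. Multiply the equation by $\varpi^2z/W$. Since $|\partial_xW|\le C(\delta)\e W$, \eqref{Pc} gives, for small $\sigma_0$ and $\e$,
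\[
\int_0^\infty\varpi^2|\jx^{1/2}z|_W^2\,dx\lesssim C(\delta)\|\varpi s\|^2+\varpi(0)^2\Big(\int\xi_1z(0)^2/W\Big)_+ .
\]
At $x=0$ put $\tilde z=z-\pi\cdot\psi_eW$, which equals $r-\delta\mu\,\pi\cdot\psi_e$ for $\xi_1>0$. As $W$ and $\psi_e$ are even in $\xi_1$,
\[
\int\xi_1z^2/W=\int\xi_1\tilde z^2/W+2\pi\cdot d\le C(\delta)\|r\|_{B_\beta}^2+C\delta|\pi|^2+2|\pi||d| .
\]
The trace inequality for $\int_{\xi_1>0}\xi_1\psi_ez$ on $(0,1)$, together with the equation, gives
\[
|\pi|\lesssim\|r\|_{B_\beta}+\|z\|_{L^2(0,1;H)}+\|s\|_{L^2(0,1;H)} .
\]
Here and in $\|z\|_H\lesssim|z|_W$ the constants do not depend on $\delta$. Fixing $\delta$ small, we obtain
\begin{equation}\label{zL2}
\|\varpi z\|+\varpi(0)|\pi|\lesssim\|\varpi s\|+\varpi(0)(\|r\|_{B_\beta}+|d|).
\end{equation}

If the incoming data are prescribed, the first inequality of this proof is an a priori estimate for every convex combination of $\cP_{V_0}$ and $\nu_{M_0}$. The method of continuity then gives a solution $z$ for each $\pi$. The affine map $\pi\mapsto\int\xi_1\psi_ez(0)$ is injective by \eqref{zL2}, hence bijective. This proves existence and uniqueness.

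Finally, subtract from $z$ the damped free transport of its incoming data, and apply Lemma \ref{boot} with $K=\nu_{M_0}-\cP_{V_0}$ and $\varpi=e^{\sigma x-2\sigma_0|x-x_0|}$. Use \eqref{zL2} and take the supremum over $x_0\ge0$.
\end{proof}

\subsection{The nonlinear problem}

We allow a small source, which is needed in Section \ref{sW}.

\begin{proposition}\label{src}
There are $\gamma_0,\e_0>0$ with the following property. Let $\e\le\e_0$ and $0<\gamma\le\gamma_0$, and let $S(x,\xi)$ be real with $\|e^{\gamma\e x}S\|_{\beta-1}\le\gamma\e^3$. Then the equation
\begin{equation}\label{eqS}
\xi_1\partial_xF=Q(F,F)+S
\end{equation}
with \eqref{B2} has a solution $(F,\rho_w)=(F[S],\rho_w[S])$ satisfying
\[
|\rho_w-1|+\|F-M_0\|_\beta\lesssim\e,\qquad\|e^{\gamma\e x}(F-M_\infty)\|_\beta\lesssim1 .
\]
For fixed $\e$ and $\gamma$, the solution is Lipschitz in $S$ for the norms $\|e^{\gamma\e x}\cdot\|_\beta$ and $\|e^{\gamma\e x}\cdot\|_{\beta-1}$. The solution for $S=0$ does not depend on $\gamma$.
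\end{proposition}

\begin{proof}
We seek $F=M^\e_{V(y)}+\e z(x,\xi)$. Set
\begin{gather*}
\mathcal N=2Q(M^\e_V-M_V,z)+\e Q(z,z)+S/\e,\\
J=\frac1\e\Big\{\int\xi_1\psi(M_\infty-M^\e_V)-\int_x^\infty\!\!\int\psi S\,d\xi\,d\tilde x\Big\},\qquad
b=(b_\psi,b_\phi)=\int\xi_1\chi z-(J,0),
\end{gather*}
where $\chi$, $\phi$, $N$, and $\cG$ are evaluated at $V(y)$. With $\pi=(\pi_0,\pi')\in\R\times\R^3$ and $\rho_w=1+\e\pi_0$, we solve
\begin{subequations}\label{sys}
\begin{gather}
\Big\{\int\xi_1\big(\phi\otimes\partial_VM^\e_V-\e z\,\partial_V\phi\big)\Big\}\dot V=NJ+\int\phi\,\mathcal N,\qquad V(0)=V_0(0)-\e\pi',\label{sysV}\\
\xi_1\partial_xz+\cP_Vz=-\xi_1\partial_VM^\e_V\cdot\dot V+\xi_1M_V\psi\cdot J+\mathcal N,\label{sysz}\\
z(0)=\e^{-1}(\rho_wM_w-M^\e_{V(0)})\quad(\xi_1>0),\qquad\textstyle\int\xi_1\psi_ez(0)=N_eJ(0).\label{sysb}
\end{gather}
\end{subequations}

\emph{Step 1: the profile.} Let $(z,\pi)$ lie in the ball $\|e^{\gamma y}z\|_\beta+|\pi|\le\ell$. Since $M_V^\e=(1-\e\xi_1)M_V+O(\e^2)$, the limit of \eqref{sysV} as $\e\to0$ is
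\[
\textstyle\Lambda\dot V=-\int\xi_1^2XM_{V_\infty}.
\]
By \eqref{Lam}, this is \eqref{prof}. Solved for $\dot V$, equation \eqref{sysV} differs from \eqref{prof} by a term bounded by $C(\ell)\e(|V-V_\infty|+e^{-\gamma y})$. This term is Lipschitz in $(V,z)$ with constant $C(\ell)\e$.

The equilibrium $V_\infty$ of \eqref{prof} is linearly stable. So for small $\gamma_0$ we have $|V_0-V_\infty|\lesssim e^{-2\gamma_0y}$, and the linearization of \eqref{prof} along $V_0$ has an evolution operator bounded by $Ce^{-2\gamma_0(y-\tilde y)}$ for $y\ge\tilde y$. Variation of constants now gives a solution of \eqref{sysV} with
\[
|V-V_0|+|\dot V-\dot V_0|\le C(\ell)\e e^{-\gamma y}.
\]
In this weighted norm, $V$ is Lipschitz in $(z,\pi)$ with constant $C(\ell)\e$.

\emph{Step 2: the fixed point.} Move $(\cP_V-\cP_{V_0})z$ to the right-hand side of \eqref{sysz}. Write the incoming data as $\pi\cdot\psi_eM_w+r$, where $r=\xi_1M_w+O(\e)$. Evaluate $s$, $r$, and $d$ at the given $(z,\pi)$, and apply Lemma \ref{lin} with $\sigma=\gamma\e$ to get a new pair.

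Up to terms whose size and Lipschitz constant are at most $C(\ell)\e$, the data $(s,r,d)$ depend only on $V_0$. The new pair therefore has norm at most $C_1+C(\ell)\e$, with $C_1$ independent of $\ell$, and the map has Lipschitz constant $C(\ell)\e$. For any $\ell\ge2C_1$ and small $\e$, there is a unique fixed point in the ball. It is Lipschitz in $S$. By uniqueness it is independent of $\gamma$ when $S=0$.

\emph{Step 3: removal of the damping.} Equation \eqref{sysz} says that
\[
\xi_1\partial_xF-Q(F,F)-S=-\e\xi_1M_V\,\chi\cdot b .
\]
Integrate it against $\psi$ and $\phi$, and use \eqref{sysV} and $\int\phi\cL_Vz=N(b_\psi+J)$. This gives
\[
\partial_xb=-\cG b+(0,Nb_\psi).
\]
Let $h=\chi\cdot\cG^{-1}b$. Then $b=\int\xi_1\chi hM_V$, and so $(0,Nb_\psi)=\int(\cL_V^*\chi)hM_V$. Hence $E=b\cdot\cG^{-1}b$ satisfies
\[
\textstyle\partial_xE=-2|b|^2+2\int h\,\cL_V^*h\,M_V+O(\e)|b|^2\le-|b|^2 .
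\]
By \eqref{sysb}, the four components of $b(0)$ that belong to even functions vanish. Since $\cG^{-1}$ couples only opposite parities, $E(0)=0$. Also $E(\infty)=0$. Thus $b\equiv0$, and $F$ solves \eqref{eqS}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Let $F^\e=F[0]$. It is nonnegative by Lemma \ref{pos}. Since $T_*/2>\max_{\mathcal K}T$, the construction also applies with $\mu$ replaced by $M[1,0,T_*/2]$, whose square root is a multiple of $\mu$. If $\ell$ was chosen large enough, the two fixed points coincide by uniqueness. This gives \eqref{Fe}.
\end{proof}

\section{Linearized problem}\label{sL}

\subsection{The Fredholm property}\label{ssF}

\begin{lemma}\label{Fred}
Fix a small $\e$ and let $\re\lambda\ge0$. On $L^2(H)$ we have $\|A(\lambda,k)\|\to0$ as $|\lambda|+|k|\to\infty$. If $k\neq0$, then $I-A(\lambda,k)$ is Fredholm of index zero.
\end{lemma}

\begin{proof}
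We use the usual velocity averaging argument. Put $\tilde g=g+(1-\nu^\e)\cR g$ for $x>0$ and $\tilde g=0$ for $x<0$. Then $\|\tilde g\|\lesssim\|g\|$ by \eqref{Rb}. The function $\cR g$ is the restriction to $x>0$ of the Fourier multiplier $(1+\lambda+i\zeta\cdot\xi)^{-1}$ applied to $\tilde g$, where $\zeta=(\zeta_1,k)$ and $\zeta_1$ is dual to $x$. As $|\lambda|+|\zeta|\to\infty$, this multiplier tends to zero boundedly and locally in measure in $\xi$. So for every compact operator $K$ on $H$,
\[
\|K(1+\lambda+i\zeta\cdot\xi)^{-1}\|_{H\to H}\to0 .
\]
It follows that $\|K\cR\|\to0$ as $|\lambda|+|k|\to\infty$, and that $1_{\{x<\ell\}}K\cR$ is compact for every $\ell$.

The function $F^\e(\cdot,\xi)$ is continuous on $[0,\infty]$ for almost every $\xi$, and $F^\e\lesssim\mu$. By Proposition \ref{Grad}(i), $x\mapsto K^\e(x)$ is norm continuous on $[0,\infty]$. Approximating it by step functions, we get both conclusions for $K^\e$ in place of $K$.

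Let $\nu_\infty$, $K_\infty$, and $\cR_\infty$ be formed with $M_\infty$. Then
\[
A-K_\infty\cR_\infty=(K^\e-K_\infty)\cR+K_\infty\cR(\nu_\infty-\nu^\e)\cR_\infty .
\]
Both terms are compact after multiplication by $1_{\{x<\ell\}}$. By \eqref{Fe} and \eqref{Rb}, their remaining parts tend to zero in norm as $\ell\to\infty$. So the difference is compact.

Now $I-K_\infty\cR_\infty$ is the Wiener--Hopf operator with symbol $I-K_\infty(\nu_\infty+\lambda+i\zeta\cdot\xi)^{-1}$. The symbol is the identity plus a compact operator that is continuous in $\zeta_1$ and vanishes at infinity. Such an operator is Fredholm if its symbol is invertible, the inverse symbol giving a parametrix.

Suppose that the symbol is not invertible at some $\zeta_1$. Then $\cL_{M_\infty}^*\varphi=(\lambda+i\zeta\cdot\xi)\varphi$ for some nonzero $\varphi\in\jx^{-1}H^*$. Multiplying by $\overline\varphi M_\infty$ and taking real parts, we find that $\varphi$ is a collision invariant. Then $(\lambda+i\zeta\cdot\xi)\varphi=0$, which is impossible since $k\ne0$. The index is zero by continuity in $\lambda$.
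\end{proof}

By Lemma \ref{boot}, every eigenfunction $G=\cR g$ satisfies $[[G]]_\beta+\|\jx G\|<\infty$. The choice $\varpi=e^{-\nu_0|x-x_0|/4}$ shows also that $\|1_{\{x>n\}}G\|_\beta\to0$.

\subsection{The impedance of the Knudsen layer}

\begin{lemma}\label{Milne}
There is a solution $\Phi(x,\xi)$ of
\[
\xi_1\partial_x\Phi+\cL_{M_w}^*\Phi=0,\qquad\Phi(0,\xi)=0\quad(\xi_1<0),\qquad\textstyle\int\xi_1\Phi M_w=1 .
\]
It has the form $\Phi=\Phi_\infty+\varphi$, where $e^{\sigma x}\jx\varphi\in L^2(H^*)$ for some $\sigma>0$, and
\[
\Phi_\infty=\xi_1+Z+\vartheta\cdot X|_{V=(0,1)},\qquad Z>0,\quad\vartheta\in\R^3 .
\]
\end{lemma}

\begin{proof}
After the change $\xi\mapsto-\xi$, this is the linear Milne problem for hard spheres with zero incoming data and prescribed mass flux. By \cite{BCN}, it has a unique bounded solution, and there is a collision invariant $\Phi_\infty$ with $e^{\sigma x}\jx^{1/2}(\Phi-\Phi_\infty)\in L^2(M_w\,d\xi dx)$ for small $\sigma>0$. The mass flux fixes the coefficient of $\xi_1$ in $\Phi_\infty$. The quantity $\int\xi_1\Phi^2M_w$ is nondecreasing in $x$, is positive at $x=0$, and tends to $2Z$. Hence $Z>0$.

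It remains to improve the velocity weight. Let $\tilde\mu=M[1,0,2T_*]$ and $W_n=\min\{\tilde\mu,nM_w\}$. This weight satisfies the analogue of \eqref{ratio}, so the transpose of $K_{M_w}$ is bounded on $L^2(W_nd\xi)$ uniformly in $n$. Multiply the equation for $\varphi$ by $e^{2\sigma x}\varphi W_n$. Since $\varphi(0)=-\Phi_\infty$ for $\xi_1<0$, we get
\[
\iint e^{2\sigma x}\jx\varphi^2W_n\,d\xi dx\lesssim1+\iint e^{2\sigma x}\varphi^2W_n\,d\xi dx .
\]
Large velocities on the right are absorbed by the left-hand side. Bounded velocities contribute a constant independent of $n$. Let $n\to\infty$ and use $\jx\mu\lesssim\tilde\mu$.
\end{proof}

\subsection{The inviscid problem}

Put $u(y)=\mathbf e\cdot U_0(y)$. As we shall see, the limit of \eqref{sc} is
\begin{equation}\label{Ray}
\dot q=\alpha\frac{(u-c)^2}{T_0}\eta+s,\qquad
\dot\eta=\alpha\Big(\frac{T_0}{(u-c)^2}-\frac35\Big)q,\qquad q(0)=iZc\,\eta(0).
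\end{equation}

\begin{lemma}\label{inv}
The function $D$ has exactly one zero $c_0$ in $\{\im c>0\}$. For small $\alpha>0$ there is $c_\alpha$, with $c_\alpha\to c_0$ as $\alpha\to0$, such that the following hold.
\begin{enumerate}
\item[(i)] If $c\ne c_\alpha$ is close to $c_\alpha$ and $s=0$, then \eqref{Ray} has only the trivial solution in $H^1(\R_+)$.
\item[(ii)] If $c=c_\alpha$, there is $s\in L^2(\R_+)$ for which \eqref{Ray} has no solution in $H^1(\R_+)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le\tau\le1$ put $\zeta=i\sqrt\tau(u_\infty-c)/c_\infty$, so that $\re\zeta\ge0$. Define $D_\tau$ by \eqref{disp} with $m=\sqrt{1+\zeta^2}$, extended continuously to $\im c=0$. Then $D_1=D$. Since $|m-\zeta|\le1$,
\[
D_\tau(c)=(T_\infty^{-1}+Z\sqrt\tau/c_\infty)c^2+O(1+|c|),
\]
so the zeros stay bounded.

There is no real zero. Indeed, let $c$ be real. If $|\zeta|\le1$, then $m$ is real, and $D_\tau(c)=0$ forces $c=u_\infty$ and then $u_\infty=0$, which is excluded. If $|\zeta|>1$, then $m=i|m|\operatorname{sgn}(u_\infty-c)$. In this case $|u_\infty-c|>c_\infty\ge|u_\infty|$, so $c$ and $u_\infty-c$ have opposite signs, and $D_\tau(c)>0$.

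Thus the number of zeros in $\{\im c>0\}$ does not depend on $\tau$. The roots of the quadratic $D_0$ have product $u_\infty^2>0$ and nonreal sum. Exactly one of them lies in $\{\im c>0\}$. So $D$ has one zero $c_0$ there, and it is simple.

Write the homogeneous system as $\dot Y=\alpha\mathsf M(y)Y$ with $Y=(q,\eta)$. The matrix $\mathsf M(\infty)$ has eigenvalues $\pm m$, and $Y_\infty=(T_\infty^{-1}(u_\infty-c)^2,-m)$ is an eigenvector for $-m$. A decaying solution $Y=e^{-\alpha my}\widetilde Y$ is given by
\[
\widetilde Y(y)=Y_\infty-\alpha\int_y^\infty e^{-\alpha(\mathsf M(\infty)+m)(\tilde y-y)}\big(\mathsf M(\tilde y)-\mathsf M(\infty)\big)\widetilde Y(\tilde y)\,d\tilde y .
\]
The exponential is bounded uniformly in $\alpha$, and $\mathsf M-\mathsf M(\infty)$ is integrable. Hence $\widetilde Y=Y_\infty+O(\alpha)$, holomorphically for $c$ near $c_0$. Every $L^2$ solution is a multiple of $Y$, because Wronskians are constant. For this solution,
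\[
q(0)-iZc\,\eta(0)=D(c)+O(\alpha).
\]
By Rouch\'e's theorem, this function has exactly one zero $c_\alpha$ near $c_0$. This proves (i).

Let $(q_0,\eta_0)$ be the decaying solution at $c_\alpha$. A solution of \eqref{Ray} satisfies $\frac d{dy}(q\eta_0-\eta q_0)=s\eta_0$, and $q\eta_0-\eta q_0$ vanishes at $0$ and at $\infty$. So there is no solution for $s=\overline{\eta_0}$.
\end{proof}

\subsection{Estimates uniform in $\e$}

In this subsection $\alpha$ is fixed, $c$ ranges over a compact subset of $\{\im c>0\}$, and
\[
W=M_0+\e\mu,\qquad\|G\|_W^2=\int_0^\infty|G|_W^2\,dy .
\]
Note that $\|G\|_H\lesssim|G|_W\le\e^{-1/2}\|G\|_H$. We decompose
\[
\textstyle G=M_0h+G^\perp,\qquad\int\psi G^\perp=0,\qquad h=h_e+w\,\xi_1/T_0,
\]
where $h_e$ is a collision invariant that is even in $\xi_1$. Thus $w=T_0\int\xi_1G$ is the normal velocity. We write $|h|$ for the norm of the coefficients of $h$, so that $|h|\lesssim|G|_W$.

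\begin{lemma}\label{en}
For small $\e$, solutions of \eqref{sc} in $L^2(H)$ satisfy
\[
\|G\|_W+\e^{-1/2}\|\jx^{1/2}G^\perp\|_W\lesssim\|S\|_W+\|e^{-\gamma_0y}w\|_{L^2(dy)} .
\]
\end{lemma}

\begin{proof}
Multiply \eqref{sc} by $\overline G/W$, integrate, and take the real part. The first term gives $\alpha\im c\,\|G\|_W^2$. Put $a=|\jx^{1/2}G^\perp|_W$.

\emph{The collision term.} We have $\int\overline h\cL^\e G=0$ and $G-Wh=G^\perp-\e\mu h$. Therefore
\[
(\cL^\e G,G)_W=\big(\cL_{V_0}G^\perp+2Q(F^\e-M_0,\,M_0h+G^\perp),\ G^\perp-\e\mu h\big)_W .
\]
Since $\e\mu/W\le1$, dominated convergence gives
\[
\theta_\e^2:=\sup_y\int\jx^6\mu\,\frac{\e\mu}W\longrightarrow0\qquad(\e\to0).
\]
By \eqref{Fe} and $|M_0h|\lesssim|h|\mu$, we have $|Q(F^\e-M_0,M_0h)|\lesssim\e|h|\jx\mu$. Hence
\[
|\jx^{1/2}\e\mu h|_W+|Q(F^\e-M_0,M_0h)|_W\lesssim\sqrt\e\,\theta_\e|h| .
\]
Passing through the norm of $H$, we also get
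\[
|\jx^{-1/2}Q(F^\e-M_0,G^\perp)|_W\lesssim\e^{-1/2}\cdot\e\|\jx^{1/2}G^\perp\|_H\lesssim\sqrt\e\,a .
\]
With \eqref{coer}, these bounds yield
\[
-\e^{-1}\re(\cL^\e G,G)_W\ge(C\e)^{-1}a^2-C\theta_\e^2|h|^2 .
\]

\emph{The transport term.} Integration by parts gives a nonnegative boundary term, plus the $y$-integral of
\[
\frac12\int\xi_1\frac{\partial_yM_0}{W^2}|M_0h+G^\perp|^2 .
\]
We have $|\partial_yM_0|\lesssim e^{-\gamma_0y}\jx^2M_0$. Also $M_0/W\le\min\{1,C\e^{-1}e^{-|\xi|^2/C}\}$, so $\jx^2M_0/W\lesssim|\log\e|$. The terms containing $G^\perp$ are thus $O(|h|a+|\log\e|a^2)$. In the remaining term, $M_0$ and $W$ are even in $\xi_1$, so only the product of $h_e$ and $w\xi_1$ contributes. That term is $O(e^{-\gamma_0y}|w||h|)$.

The lemma now follows from Young's inequality.
\end{proof}

\begin{lemma}\label{lim}
Let $\e_j\to0$ and $c_j\to c$ with $\im c>0$. Let $G_j$ solve \eqref{sc} with sources $S_j$. Assume that $\|G_j\|_W\lesssim1$ and $\|S_j-s\xi_1M_0\|_W\to0$ for some $s\in L^2(\R_+)$. Then \eqref{Ray} has a solution $(q,\eta)\in H^1(\R_+)$ such that, along a subsequence, $w_j\to i(u-c)\eta$ locally uniformly on $[0,\infty)$.
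\end{lemma}

\begin{proof}
By Lemma \ref{en}, $\|G_j^\perp\|_W\to0$. Along a subsequence, $h_j\rightharpoonup h$ in $L^2(dy)$. The conservation laws
\[
\partial_y\int\xi_1\psi G_j=\int\psi\{S_j-i\alpha(\mathbf e\cdot\xi-c_j)G_j\}
\]
show that the fluxes $\int\xi_1\psi G_j$ are bounded in $H^1(\R_+)$. So they converge locally uniformly to $\int\xi_1\psi M_0h$.

In the limit, the conservation laws are the linearized Euler equations. Let $q=\int\xi_1^2M_0h$ be the pressure perturbation, $w$ the normal velocity, and $v$ the velocity perturbation along $\mathbf e$. Then
\begin{gather*}
i\alpha(u-c)w+T_0\dot q=T_0s,\qquad i\alpha(u-c)v+\dot uw+i\alpha T_0q=0,\\
\tfrac35i\alpha(u-c)q+\dot w+i\alpha v=0 .
\end{gather*}
Eliminating $v$ and setting $w=i(u-c)\eta$, we obtain the differential equations in \eqref{Ray}.

For the boundary condition we use the variable $x=y/\e$ and the function $\varphi$ of Lemma \ref{Milne}. Omitting the index $j$, we have
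\[
\partial_x\int\xi_1\varphi G=\int\varphi\big\{2Q(F^\e-M_w,G)+\e S-i\e\alpha(\mathbf e\cdot\xi-c)G\big\}.
\]
By \eqref{Fe}, $|F^\e-M_w|\lesssim\e(1+x)\mu$. The norms of $G$ and $S$ in $L^2(dx;H)$ are $O(\e^{-1/2})$. Integration over $x>0$ therefore gives $\int\xi_1\varphi(0)G(0)=O(\sqrt\e)$.

On the other hand $\Phi(0)G(0)=0$, since the two factors are supported in opposite half-spaces of velocities. Hence $\int\xi_1\Phi_\infty G_j(0)\to0$. This is a combination of the fluxes, so in the limit
\[
\textstyle0=\int\xi_1\Phi_\infty M_wh(0)=q(0)+Zw(0).
\]
As $u(0)=0$, this is the boundary condition in \eqref{Ray}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\mathbb D\subset\{\im c>0\}$ be an arbitrarily small closed disc centered at $c_\alpha$. It suffices to show that, for all small $\e$, problem \eqref{sc} with $S=0$ has a nontrivial solution for some $c\in\mathbb D$.

We first claim that, for small $\e$,
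\begin{equation}\label{unif}
\|G\|_W\lesssim\|S\|_W\qquad\text{for all solutions of \eqref{sc} with }c\in\partial\mathbb D .
\end{equation}
Otherwise there are $\e_j\to0$, $c_j\to c\in\partial\mathbb D$, and solutions with $\|G_j\|_W=1$ and $\|S_j\|_W\to0$. By Lemmas \ref{lim} and \ref{inv}(i), a subsequence of $w_j$ tends to zero locally uniformly. It is bounded in $L^2$, so $\|e^{-\gamma_0y}w_j\|_{L^2}\to0$. This contradicts Lemma \ref{en}.

Now suppose that, along a sequence $\e_j\to0$, no $c\in\mathbb D$ gives an eigenvalue. Take $s$ from Lemma \ref{inv}(ii) and put $S=s\xi_1M_0$. By Lemma \ref{Fred}, problem \eqref{sc} has a solution $G_j(c)$ that is holomorphic in $c$ near $\mathbb D$. By \eqref{unif} and the maximum principle, $\|G_j(c_\alpha)\|_W\lesssim1$. Lemma \ref{lim} then gives a solution of \eqref{Ray} at $c=c_\alpha$, contrary to the choice of $s$.
\end{proof}

\section{Instability for the nonlinear problem}\label{sN}

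We adapt the classical instability argument for maps \cite[Section 5.1]{He} so that the initial perturbation is nonnegative.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\cS(t)$ be the solution operator of the linear part of \eqref{pert} on $\cX$, and put $\cS=\cS(1)$. It is obtained from the damped transport by Duhamel's formula with the bounded operator $K^\e$. Time integration of the damped transport gains a factor $\jx^{-1}$ in $L^\infty$. By Proposition \ref{Grad}(iii) and the contraction principle, small data therefore give a unique mild solution of \eqref{pert} on $[0,1]$, with
\begin{equation}\label{one}
\sup_{0\le t\le1}\|G(t)-\cS(t)G(0)\|_\cX\lesssim\|G(0)\|_\cX^2 .
\end{equation}

The spectral radius $r$ of $\cS$ exceeds one. For the norm $\|\cdot\|_\beta$ this follows at once from the growing mode $e^{\lambda t+ik\cdot x'}G$ of Theorem \ref{T1}. For the norm $[[\cdot]]_\beta$, multiply the mode by a smooth cutoff in $x'$ at scale $n$. Its $L^2$ norm is of order $n$, while its $L^\infty$ norm and the $L^2$ norm of the error in the equation stay bounded. Letting $n\to\infty$ gives $\|\cS(t)\|\gtrsim e^{t\re\lambda}$.

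Choose $1<r_1<r<r_2<r_1^2$, and let $\Pi=1_{\{|\xi|\le\ell\}}$. By Duhamel's formula and Proposition \ref{Grad}(i), the operator $\mathcal T=(I-\Pi)\cS$ has norm at most $1/2$ for large $\ell$. In view of the identity
\[
\cS^n=\mathcal T^n+\sum_{j=1}^n\cS^{n-j}\Pi\,\cS\,\mathcal T^{j-1},
\]
the sequence $r_1^{-n}\|\cS^n\Pi\|$ must be unbounded. By the uniform boundedness principle, there is a real $g=\Pi g$ for which $r_1^{-n}\|\cS^ng\|_\cX$ is unbounded. Replacing $g$ by its positive or its negative part, we may assume $g\ge0$.

There are infinitely many $N$ at which $r_1^{-n}\|\cS^ng\|_\cX$ attains its maximum over $0\le n\le N$. For such $N$ take $G(0)=\delta g$ with $\delta=2\theta/\|\cS^Ng\|_\cX$. Then
\[
\|\cS^nG(0)\|_\cX\le2\theta r_1^{n-N}\qquad(0\le n\le N),
\]
with equality at $n=N$. Suppose that $\|G(j)\|_\cX\le3\theta r_1^{j-N}$ for $j<n\le N$. Then \eqref{one} and $\|\cS^j\|\lesssim r_2^j$ give
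\[
\|G(n)-\cS^nG(0)\|_\cX\lesssim\sum_{j<n}r_2^{n-j}\theta^2r_1^{2(j-N)}\lesssim\theta^2r_1^{2(n-N)} .
\]
For small $\theta$, independent of $N$, this is at most $\theta r_1^{n-N}$. The induction closes, and $\|G(N)\|_\cX\ge\theta$. Finally $\delta\lesssim r_1^{-N}$, and $F^\e+G\ge0$ by Lemma \ref{pos}.
\end{proof}

\section{Travelling waves}\label{sW}

We fix a small $\e$ and use the wave number as the bifurcation parameter. No simplicity or transversality of eigenvalues is assumed.

\subsection{The critical wave number}

Write $A(\lambda,\kappa)$ for $A(\lambda,\kappa\mathbf e)$. By Theorem \ref{T1}, there is an eigenvalue with $\re\lambda>0$ for $\kappa=\kappa_0:=\e\alpha$. We work in the range $\re\lambda\ge0$, $\kappa\ge\kappa_0/2$.

By \eqref{Rb}, $\|e^{\sigma x}Ae^{-\sigma x}-A\|=O(\sigma)$ uniformly. By Lemma \ref{Fred} and compactness, we can choose $\sigma=\gamma\e$, with $0<\gamma\le\gamma_0$, so that on $e^{-\sigma x}L^2(H)$ the operator $I-A$ is Fredholm of index zero, and $\|A\|\le1/2$ for large $|\lambda|+\kappa$. The weight can only decrease the kernel and increase the cokernel, so the kernel is unchanged. Let
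\[
\mathcal Y=\{g:\ [[e^{\sigma x}g]]_{\beta-1}<\infty\}.
\]
This space is dense in $e^{-\sigma x}L^2(H)$. By \eqref{L2Li}, $I-A$ is Fredholm of index zero on $\mathcal Y$ with the same kernel, and its inverse is uniformly bounded for large $|\lambda|+\kappa$.

Let $\Sigma$ be the compact set of pairs $(\lambda,\kappa)$ at which $I-A$ is not invertible. By \eqref{Rb}, $A$ extends holomorphically in both variables near each point. Near a point of $\Sigma$, split off the kernel and the cokernel. The Schur complement is a holomorphic square matrix, which is singular exactly where $I-A$ is. For fixed $\kappa$ its determinant has isolated zeros, by the analytic Fredholm theorem. Put
\[
\kappa_*=\sup\{\kappa:\ (\lambda,\kappa)\in\Sigma\text{ for some }\lambda\text{ with }\re\lambda>0\}.
\]
The condition is open in $\kappa$. So $\kappa_0<\kappa_*<\infty$, and there is no eigenvalue with $\re\lambda>0$ for $\kappa\ge\kappa_*$. By compactness, some point $(i\omega_*,\kappa_*)$ with $\omega_*\in\R$ is a limit of points of $\Sigma$ with $\re\lambda>0$.

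\begin{lemma}\label{iso}
Every point of $\Sigma_0=\Sigma\cap\{\re\lambda=0\}$ with $\kappa\ge\kappa_*$ is isolated in $\Sigma_0$.
\end{lemma}

\begin{proof}
Otherwise, take a non-isolated point with the largest wave number $\kappa_1\ge\kappa_*$. By Puiseux's theorem, for some integer $l$ the nearby zeros of the determinant at $\kappa=\kappa_1\pm s^l$ are given by finitely many holomorphic functions $\lambda=if(s)$. For one sign and one $f$, the value $f(s)$ is real along a sequence $s\downarrow0$. So $f$ has real Taylor coefficients.

Let $\kappa>\kappa_1$ be close to $\kappa_1$, and choose $s\in\mathbb C$ with $\kappa_1\pm s^l=\kappa$. Then $if(s)$ and $if(\bar s)$ are both zeros at $\kappa$, and their real parts are opposite. Neither real part is positive, so both vanish. Thus $\Sigma_0$ contains an arc with $\kappa>\kappa_1$, contrary to the choice of $\kappa_1$.
\end{proof}

For $n\ge1$ let $d_n=\dim\ker(I-A(in\omega_*,n\kappa_*))$. Only finitely many $d_n$ are nonzero. Let $\mathsf B_n(\lambda,\kappa)$ be the $d_n\times d_n$ Schur complement of $I-A(n\lambda,n\kappa)$ near $(i\omega_*,\kappa_*)$. For $0<\varrho'\ll\varrho\ll1$ set
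\[
\Omega=\{p=(\omega,\kappa):\ |\omega-\omega_*|\le\varrho,\ |\kappa-\kappa_*|\le\varrho'\},\qquad p_*=(\omega_*,\kappa_*).
\]
By Lemma \ref{iso}, $\det\mathsf B_n(i\omega,\kappa)\neq0$ on $\Omega\setminus\{p_*\}$. Let $\iota_n$ be its winding number along $\partial\Omega$.

\begin{lemma}\label{wind}
We have $\iota_1\ne0$, and $\iota_n=0$ for $n\ge2$.
\end{lemma}

\begin{proof}
Consider the box $\{0\le\re\lambda\le\varrho,\ (\im\lambda,\kappa)\in\Omega\}$. The function $\det\mathsf B_n$ has no zeros on the faces $\re\lambda=\varrho$ and $\im\lambda=\omega_*\pm\varrho$. Hence, up to sign, $\iota_n$ is the difference of its numbers of zeros on the faces $\kappa=\kappa_*\pm\varrho'$.

For $n\ge2$ both numbers vanish, because $n\kappa>\kappa_*$. For $n=1$ the number at $\kappa_*+\varrho'$ vanishes. The number on a slice $\kappa\in[\kappa_*-\varrho',\kappa_*)$ does not depend on $\kappa$, and it is positive by the choice of $\omega_*$.
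\end{proof}

\subsection{Existence of travelling waves}

The last step below is the topological argument for Hopf bifurcation; see \cite{AY,IV}.

\begin{proof}[Proof of Theorem \ref{T3}]
We seek
\[
F=F^\e+\sum_{n\in\mathbb Z}G_n(x,\xi)\,e^{in(\omega t+\kappa\mathbf e\cdot x')} .
\]
Let $p\in\Omega$, and let $g=(g_n)_{n\ge1}$ be small in $\ell^1(\mathcal Y)$. Put $G_n=\cR(in\omega,n\kappa\mathbf e)g_n$ and $G_{-n}=\overline{G_n}$. We solve the equation for the mean by Proposition \ref{src}:
\[
S=\sum_{n\neq0}Q(G_n,G_{-n}),\qquad G_0=F[S]-F^\e,\qquad\rho_w=\rho_w[S].
\]
Then $\|e^{\sigma x}G_0\|_\beta+|\rho_w-\rho_w^\e|=O(\|g\|_{\ell^1(\mathcal Y)}^2)$. Problem \eqref{B} reduces to
\begin{equation}\label{bif}
\big(I-A(in\omega,n\kappa)\big)g_n=\sum_{l\in\mathbb Z}Q(G_l,G_{n-l}),\qquad n\ge1 .
\end{equation}
Each product on the right decays like $e^{-2\sigma x}$, and $B_{\beta-1}\subset H$. By \eqref{Rb} and Proposition \ref{Grad}(iii), the right-hand side is $O(\|g\|^2_{\ell^1(\mathcal Y)})$ in $\ell^1(\mathcal Y)$, with Lipschitz constant $O(\|g\|_{\ell^1(\mathcal Y)})$. It is continuous in $p$, and it is equivariant under $g_n\mapsto e^{in\vartheta}g_n$, $\vartheta\in\R$.

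Apply the Lyapunov--Schmidt reduction. On the complement of the kernels, the linear part has an inverse that is uniformly bounded and strongly continuous in $p$. The contraction principle reduces \eqref{bif} to a continuous equivariant equation
\[
f(p,\zeta)=\big(\mathsf B_n(i\omega,\kappa)\zeta_n\big)_n+O(|\zeta|^2)=0,\qquad\zeta\in\bigoplus_n\mathbb C^{d_n}=\mathbb C^d .
\]

Let $n_1=1,n_2,\dots,n_d$ be the weights of the coordinates of $\mathbb C^d$. For $a\in S^{2d-1}$ and small $r>0$, substitute $\zeta=r(a_1^{n_1},\dots,a_d^{n_d})$. By equivariance, $f$ becomes a section of a complex vector bundle of rank $d$ over the $2d$-dimensional manifold $\Omega\times\mathbb{CP}^{d-1}$. Over $\partial\Omega$ it is homotopic to its linear part through nonvanishing sections.

Identify the $p$-plane with $\mathbb C$, oriented so that $\iota_1>0$. Loops of invertible complex matrices are classified by the winding number of the determinant. By Lemma \ref{wind}, the section is therefore homotopic over $\partial\Omega$, again without zeros, to
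\[
\big((p-p_*)^{\iota_1}a_1,\ a_2^{n_2},\ \dots,\ a_d^{n_d}\big).
\]
On $\Omega\times\mathbb{CP}^{d-1}$ this section has the single zero $(p_*,[1:0:\dots:0])$, of index $\iota_1n_2\cdots n_d\ne0$. So the relative Euler number is nonzero, and $f$ must vanish somewhere.

For every small $r$ we thus obtain a solution of \eqref{bif} with $p\in\Omega$ and $0<\|g\|_{\ell^1(\mathcal Y)}\lesssim r$. The corresponding $F$ has a nonzero mode with $n\ge1$, and $F\ge0$ by Lemma \ref{pos}. Letting $\Omega$ shrink to $p_*$ and $r\to0$ completes the proof.
\end{proof}

\end{document}
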